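\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{Ricci flow with surgery beyond positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a Ricci flow with surgery under a pointwise curvature condition which allows negative isotropic curvature. Let $n \geq 6$ and $\theta>0$. We consider compact manifolds of positive scalar curvature whose isotropic curvature is at least $\theta |\Ric_0| - \varepsilon \scal$, where $\varepsilon>0$ depends only on $n$ and $\theta$. Such a manifold is an orbifold connected sum of quotients of $S^{n-1} \times \mathbb{R}$, finite quotients of compact symmetric spaces, and almost symmetric biquotients. No topological or noncollapsing assumption is needed.

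Every compact manifold with positive isotropic curvature satisfies the condition for some $\theta$. So does every connected sum of symmetric spaces of compact type, with a suitable metric. The result fails for $\theta=0$. In dimension $5$, we prove it for a neighborhood of Brendle's cones.
\end{abstract}
\maketitle

\section{Introduction}

Hamilton \cite{Hamilton1} introduced the Ricci flow in order to deform three-manifolds of positive Ricci curvature to space forms. Convergence theorems of this kind are now known in all dimensions; see \cite{Hamilton2}, \cite{Bohm-Wilking}, \cite{Brendle-Schoen1}, \cite{Brendle1}.

Curvature conditions which are stable under connected sums require surgery. The first such result is due to Hamilton \cite{Hamilton3}, and concerns four-manifolds with positive isotropic curvature (PIC); see also \cite{Chen-Zhu}, \cite{Chen-Tang-Zhu}. Perelman \cite{Perelman} treated arbitrary metrics in dimension $3$. For $n \geq 5$, Brendle \cite{Brendle3} introduced the cones
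\[\mathcal{C}_{\sigma,0} = \{S + H \owedge \id: S \in PIC2, \ \Ric_0(S)=0, \ \tr(H) \, \id \geq (n-2\sigma) H\},\]
where $\Ric_0$ is the trace-free Ricci tensor. He proved that a compact manifold with curvature in the interior of $\mathcal{C}_{2,0}$, and without non-trivial incompressible space forms, is a connected sum of quotients of $S^n$ and $S^{n-1} \times \mathbb{R}$. The curvature assumption was relaxed to PIC by Brendle \cite{Brendle4} for $n \geq 12$, by Chen \cite{Chen} for $n \geq 9$, by Cho \cite{Cho} for $n=8$, and by Brendle and Tsiamis \cite{Brendle-Tsiamis} for all $n \geq 5$. Chow and Wang \cite{Chow-Wang} used minimal surfaces for $n=5,6$. Huang \cite{Huang} uses orbifolds to remove the topological assumption for $n \geq 12$.

The compact symmetric spaces other than the sphere lie on the boundary of the PIC cone, and in this sense the results above are sharp. In this paper, we cross this boundary, and show that the symmetric spaces then appear as new summands. For the sphere theorem, a step of this kind was taken by Petersen and Tao \cite{Petersen-Tao} under a global pinching assumption. Our assumption is pointwise, so there may be any number of summands, at unrelated scales.

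Let $\iota(R)$ denote the minimum of $R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}$ over all orthonormal four-frames, and let $I = \id \owedge \id$.

\begin{theorem}
\label{flow}
Given $n \geq 6$ and $\theta>0$, there exists $\varepsilon>0$ with the following property. Let $(M,g_0)$ be a compact $n$-manifold with $\scal>0$ and
\begin{equation}
\label{hypothesis}
\iota(R) \geq \theta \, |\Ric_0| - \varepsilon \scal
\end{equation}
at each point. Then there is a Ricci flow with surgery starting from $(M,g_0)$, in the class of orbifolds with isolated singularities. It has finitely many surgeries, on necks with cross-section $S^{n-1}/\Gamma$, and becomes extinct in finite time.

The same holds for $n=5$ if \eqref{hypothesis} is replaced by $R + \varepsilon \scal I \in \mathcal{C}_{\sigma,0}$, where $\sigma \in (1,2)$ and $\varepsilon = \varepsilon(\sigma)>0$.
\end{theorem}

To form an orbifold connected sum, one removes balls around pairs of points with the same local group, possibly in the same component, and identifies their boundaries.

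\begin{theorem}
\label{classification}
A manifold as in Theorem \ref{flow} is diffeomorphic to an orbifold connected sum of finitely many pieces of the following types:
\begin{itemize}
\item[(a)] compact quotients of $S^{n-1} \times \mathbb{R}$ by standard isometries;
\item[(b)] quotients of compact simply connected symmetric spaces by finite groups of isometries;
\item[(c)] biquotients $G/K'$. Here, $G/K$ is a symmetric space of compact type with a Hermitian factor, and $K'$ is a compact group of isometries of a bi-invariant metric on $G$ which is locally isomorphic to $K$ and has finite stabilizers.
\end{itemize}
The pieces of type (c) carry metrics which are locally as close to $G/K$ as we wish, if $\varepsilon$ is sufficiently small.
\end{theorem}

\begin{remark}
\begin{itemize}
\item A compact PIC manifold satisfies \eqref{hypothesis} for some $\theta$. In this case, the proof produces only quotients of $S^n$ and $S^{n-1} \times \mathbb{R}$.
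\item If $\theta$ is small, the strict form of the hypothesis defines an open convex cone which contains the curvature tensor of $S^{n-1} \times \mathbb{R}$. By Hoelzel's theorem \cite{Hoelzel}, it is stable under connected sums. Hence, all connected sums of symmetric spaces of compact type occur. Examples are sums of copies of $\mathbb{CP}^{n/2}$, $\mathbb{HP}^{n/4}$, and $S^{n-k} \times S^k$ with $2 \leq k \leq n-2$. These admit no PIC metric by \cite{Micallef-Moore}.
\item One cannot take $\theta=0$ or $\sigma=2$. In either case, the product of a small round $S^{n-2}$ with any closed surface would be allowed.
\item Type (c) cannot be omitted. Divide $S^3 \times S^5$ by the circle action with weights $(N,N;1,1,1)$, as in \cite{Wang-Ziller}. For suitable radii, the quotients converge locally to the Einstein product $S^2 \times S^5$ as $N \to \infty$. They are simply connected and have $H^4 = \mathbb{Z}/N^2$.
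\item We do not know whether \eqref{hypothesis} suffices for $n=5$. The restriction $n \geq 6$ enters only in Step 5 of the proof of Theorem \ref{cones}. The constant $\varepsilon$ is not explicit.
\end{itemize}
\end{remark}

In Section \ref{pinching}, we construct preserved cones which exhaust the interior of the PIC cone and meet its boundary only in Einstein tensors. In Section \ref{local}, we define the surgery and prove a local curvature estimate which needs no volume bound. In Section \ref{symmetric}, we show that a component is almost symmetric unless its curvature enters the interior of the cone in time. In Section \ref{necks}, we describe the regions of high curvature. The flow is constructed in Section \ref{construction}.

\section{Curvature pinching estimates}
\label{pinching}

We write Hamilton's ODE as $R' = Q(R) = R^2 + R^\#$, where $(R^2)_{ijkl} = \sum_{p,q} R_{ijpq} R_{klpq}$. Let $B$ be the polarization of $Q$, and let $(R*H)_{ik} = \sum_{j,l} R_{ijkl} H_{jl}$. Then $\Ric' = 2R*\Ric$. By Lemma 2.1 in \cite{Brendle3},
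\begin{equation}
\label{algebra}
\begin{aligned}
B(R,H \owedge \id) &= \Ric(R) \owedge H + (R*H) \owedge \id, \\
Q(H \owedge \id) &= (n-2) H \owedge H + (2\tr(H) H - 2H^2 + |H|^2 \id) \owedge \id.
\end{aligned}
\end{equation}
The symbols $PIC$, $PIC1$, $PIC2$ denote the usual closed cones. For a symmetric bilinear form $U$ on $\wedge^2 \mathbb{R}^n$, which need not satisfy the Bianchi identity, $U \in PIC$ means that $U(\zeta,\bar\zeta) \geq 0$ for all $\zeta = (e_1+ie_2) \wedge (e_3+ie_4)$. This implies
\begin{equation}
\label{four}
U_{1313}+U_{1414}+U_{2323}+U_{2424} \geq 0.
\end{equation}
In particular, the quantity $m_U(e_1,e_2) := \sum_{p \geq 3} (U_{1p1p}+U_{2p2p})$ is then nonnegative. For $n \geq 5$, curvature tensors in $PIC$ satisfy $|R| \leq C \scal$.

By an \emph{invariant set} we mean a closed, convex, $O(n)$-invariant set which is preserved by the ODE. A \emph{cylinder} is the curvature tensor of a round $S^{n-1} \times \mathbb{R}$ of any radius. We will use the following three results.

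\begin{theorem}[S.~Brendle \cite{Brendle1}]
\label{pic1}
In each dimension at least $4$, every compact subset of the interior of $PIC1$ lies in an invariant set whose asymptotic cone is the ray through $I$.
\end{theorem}

\begin{theorem}[S.~Brendle, R.~Tsiamis \cite{Brendle-Tsiamis}, Theorem 1.3]
\label{bt}
For $n \geq 5$, there is a continuous family of transversally invariant cones $\hat{C}(b)$, $0<b<\bar{b}$, with the following properties. For each small $\vartheta>0$ there is a $b_0$ such that, for all $A>0$, the conditions $R - \vartheta \scal I \in PIC$ and $\Ric_{11}+\Ric_{22} \geq \vartheta \scal - A$ imply $R + AI \in \hat{C}(b_0)$. Moreover, if $b_j \nearrow \bar{b}$, there are numbers $\epsilon_j \searrow 0$ such that $R + \epsilon_j \scal I \in PIC1$ for all $R \in \hat{C}(b_j)$.
\end{theorem}

\begin{lemma}[cf. B.~Wilking \cite{Wilking}]
\label{wilking}
Let $S$ be a curvature operator with image in a subalgebra $\mathfrak{h} \subset \mathfrak{so}(n)$, and let $\zeta \in \mathfrak{h}^{\mathbb{C}}$. Suppose that $S \geq U$, where the Hermitian form $U$ is nonnegative on the orbit of $\zeta$ under $\exp(\mathfrak{h}^{\mathbb{C}})$ and vanishes at $\zeta$. Then $S^\#(\zeta,\bar\zeta) \geq 0$.
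\end{lemma}

\textbf{Proof.}
Taking the Laplacian along holomorphic curves in the orbit shows that $U$, and hence $S$, is nonnegative on $[\zeta,\mathfrak{h}^{\mathbb{C}}]$. Since $S$ is real, it is also nonnegative on $[\bar\zeta,\mathfrak{h}^{\mathbb{C}}]$. These are the images of $\mathrm{ad}_\zeta$ and its adjoint. Finally, $S^\#(\zeta,\bar\zeta)$ is a positive multiple of $\tr(\mathrm{ad}_\zeta \, S \, \mathrm{ad}_\zeta^* \, S)$. \\

\begin{definition}
\label{admissible}
An invariant cone $\cD$ with $I$ in its interior is \emph{admissible} if the following holds:
\begin{itemize}
\item[(i)] $\iota(R) \geq c \, |\Ric_0|$ on $\cD$ for some $c>0$.
\item[(ii)] If $R \in \cD$ and $\Ric_0 \neq 0$, then $Q(R)$ lies in the interior of the tangent cone to $\cD$ at $R$.
\item[(iii)] Each compact subset of the interior of $\cD$ lies in an invariant set $F \subset \cD$ with the following properties. The set $F$ contains all cylinders and a conical neighborhood of $I$. Every non-zero element of its asymptotic cone lies in $PIC1$, has $\iota>0$, and either has $\Ric>0$ or is a cylinder.
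\end{itemize}
\end{definition}

\begin{theorem}
\label{cones}
For $n \geq 6$ and $\theta>0$, the cone $\{\iota \geq \theta |\Ric_0|\}$ is contained in an admissible cone. For $n \geq 5$ and $\sigma \in (1,2)$, the cone $\mathcal{C}_{\sigma,0}$ is admissible.
\end{theorem}

\textbf{Proof.}
The second statement follows from \cite{Brendle3}. Indeed, write $H = k \, \id - A$ with $A \geq 0$ and $\tr A = 2\sigma k$. Then $\iota \geq 4(2-\sigma)k$, which gives (i). Invariance is Theorem 2.5 there. The term $T$ in its proof is positive definite if $H \neq 0$, and moving a small multiple of $I$ from $S'$ to $H' \owedge \id$ gives (ii). Property (iii) follows from Proposition 2.3 and Theorem 2.7 there, after rescaling.

Now let $n \geq 6$ and $\gamma = \frac{1}{n}$. We will choose $\omega$ large, and then $\beta>0$ small. Consider triples $(R,\rho,N)$, where $\rho \in \mathbb{R}$ and $N$ is a symmetric bilinear form on $\wedge^2 \mathbb{R}^n$. Put
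\[X = \Ric(R) - \rho \, \id, \quad H = \beta X + (\tfrac{1}{2}-\gamma) \beta^2 \tr(X) \, \id, \quad S = R - H \owedge \id.\]
Let $\mathcal{E}$ be the closed convex cone of triples which satisfy, for all orthonormal pairs $e_1,e_2$,
\begin{itemize}
\item[(a)] $X_{11}+X_{22} \geq 0$;
\item[(b)] $\tr X \geq 2X_{11}$;
\item[(c)] $N \geq 0$ and $U := S-N \in PIC$;
\item[(d)] $(X_{22}-X_{11})^2 \leq \omega \tr(X) \, m_N(e_1,e_2)$.
\end{itemize}
Let $\cD$ be the image of $\mathcal{E}$ under $(R,\rho,N) \mapsto R$. The tensor $N$ and condition (d) are adapted from \cite{Brendle4} and \cite{Brendle-Tsiamis}. The variable $\rho$ is what allows Einstein tensors with $\iota=0$. \\

\textit{Step 1:} We compare $\cD$ with the cones $\{\iota \geq \theta |\Ric_0|\}$. By (a), $|X| \leq C \tr X$. The isotropic curvature of $H \owedge \id$ on a four-frame is $2\sum_{i=1}^4 H_{ii}$. Therefore,
\begin{equation}
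\label{margin}
\iota(R) \geq \beta^2 \tr X
\end{equation}
on $\mathcal{E}$, which gives (i). Moreover, $|\rho|+|N| \leq C(\beta) \scal$, so $\cD$ is closed.

Conversely, fix a small $\theta_1>0$, and suppose that $(R,\rho)$ satisfies (a), (b), and $\iota(R) \geq \theta_1 \tr X$. If $\omega$ is large and $\beta$ is small, then $N = \frac{\theta_1}{16} \tr(X) I$ satisfies (c) and (d). This applies to every $R$ with $\iota \geq \theta |\Ric_0|$, taking $X = \Ric_0 + |\Ric_0| \, \id$. It also applies to cylinders and to tensors near $I$, taking $\rho = \frac{1}{4n} \scal$. \\

\textit{Step 2:} We evolve triples by
\[R' = Q(R), \qquad \rho' = 2\rho^2 + (2-\gamma) \beta |X|^2, \qquad N' = S^2 + \beta^3 |X|^2 I.\]
Then $X' = 2R*X + 2\rho X - (2-\gamma)\beta |X|^2 \id$. Consequently,
\begin{align}
(\tr X)' &= 4\rho \tr X + (2 - (2n-1)\beta) |X|^2, \label{trace} \\
X' &= 2S*X + 2\rho X + \beta \, (2\tr(X) X - 4X^2 + \gamma |X|^2 \id) \label{X} \\
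&\quad + (2-4\gamma) \beta^2 \tr(X) (\tr(X) \, \id - X). \notag
\end{align}
Next, we use \eqref{algebra} and the identity $Q(R) = Q(S) + 2B(R,H \owedge \id) - Q(H \owedge \id)$. The terms involving $\rho$ and $R*X$ cancel, and we obtain
\begin{equation}
\label{U}
U' = S^\# + (2\beta - (n-2)\beta^2) X \owedge X + \beta^2 \, Y \owedge \id + O(\beta^3 |X|^2),
\end{equation}
where $Y = 2X^2 - 4\gamma \tr(X) X + \gamma |X|^2 \id$. We also note that
\begin{equation}
\label{ricS}
\Ric(S) = (1-(n-2)\beta) X + (\rho + O(\beta |X|)) \, \id.
\end{equation}
In Steps 3--5, we assume $X \neq 0$ and show that each of the inequalities (a)--(d) improves strictly whenever it is an equality. \\

\textit{Step 3:} We begin with (c). Clearly, $N'>0$. Suppose that $U(\zeta,\bar\zeta)=0$. Then $S^\#(\zeta,\bar\zeta) \geq 0$ by Lemma \ref{wilking}. The number $(X \owedge X)(\zeta,\bar\zeta)$ is a positive multiple of the determinant of the Hermitian form $X$ on the isotropic plane $\zeta$. By (a), it is nonnegative. If it vanishes, we may choose the frame so that $X_{11}+X_{22}=0$. In that case, $(\tr X)^2 \leq (n-2)|X|^2$, and
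\[\sum_{i=1}^4 Y_{ii} \geq 4\gamma |X|^2 + \sum_{i=3}^4 (2X_{ii}^2 - 4\gamma \tr(X) X_{ii}) \geq 4\gamma |X|^2 - 4\gamma^2 (\tr X)^2 \geq 8\gamma^2 |X|^2.\]
By compactness, \eqref{U} gives $U'(\zeta,\bar\zeta)>0$ if $\beta$ is small. \\

\textit{Step 4:} Suppose that equality holds in (d). Let $d = X_{22}-X_{11}$ and $W^2 = m_{S^2}(e_1,e_2)$. Then $|S_{ipkl}| \leq W$ whenever $i \leq 2 < p$. Hence, \eqref{ricS} gives
\[|d| + |X_{ip}| \leq CW \quad (i \leq 2<p), \qquad |S_{1212}-\rho| \leq C(W+|X|).\]
Moreover, $(S*X)_{22}-(S*X)_{11} = -S_{1212} \, d + O(W|X|)$ and $(X^2)_{22}-(X^2)_{11} = O(W|X|)$. Therefore, \eqref{X} implies $|d'| \leq CW|X|$. Since $n\rho + \tr X = \scal \geq 0$, we have $(\tr X)' \geq -C (\tr X)^2$. Thus,
\[(\omega \tr(X) \, m_N - d^2)' > \omega \tr(X) W^2 - C \tr(X) \, d^2 - C \tr(X) W^2 \geq 0\]
if $\omega$ is large. Here, $C$ is independent of $\omega$ and $\beta$. We now fix $\omega$. \\

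\textit{Step 5:} For (a) and (b), we use an eigenbasis of $X$, with eigenvalues $X_1 \leq \hdots \leq X_n$. Let $s = \max\{-X_1,0\}$ and $K_{pq} = S_{pqpq}$. Note that $X_p \geq s$ for $p \geq 2$.

\textit{Case 1:} Suppose that $X_1+X_2=0$. By \eqref{four}, any two of the numbers $u_p = U_{1p1p}+U_{2p2p}$, $p \geq 3$, have nonnegative sum. By (b), none of $X_3,\hdots,X_n$ exceeds the sum of the others. Hence, $\sum_{p \geq 3} u_p X_p \geq 0$. Using (d), we obtain
\[(S*X)_{11}+(S*X)_{22} \geq s \, m_N(e_1,e_2) \geq \frac{4s^3}{\omega \tr X}.\]
Therefore,
\[(X_{11}+X_{22})' \geq \frac{8s^3}{\omega \tr X} + \beta \, (2\gamma |X|^2 - 8s^2) - C\beta^2 |X|^2.\]
This is positive if $\beta$ is small.

\textit{Case 2:} Suppose that $X_n = \sum_{p<n} X_p$. Then \eqref{X} gives
\begin{align*}
(\tr X - 2X_{nn})' &= 2\sum_{p<n} X_p \, m_S(e_p,e_n) + 4\beta \sum_{p<n} X_p (X_n-X_p) \\
&\quad + (n-2)\gamma\beta |X|^2 + O(\beta^2 |X|^2).
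\end{align*}
The second sum is at least $-Cs \tr X$. The first is at least $sZ$, where $Z = \sum_{1<p<n} m_S(e_p,e_n) - m_S(e_1,e_n)$. So it suffices to show that $Z \geq \frac{1}{4} \tr X$. Let $k=n-2$, and put $y_1 = \sum_p K_{1p}$, $y_n = \sum_p K_{np}$, and $y = \sum_{p \neq q} K_{pq}$, where $p,q$ range over $2,\hdots,n-1$. Then
\[Z = k K_{1n} + (k-2) y_n + y.\]
Averaging \eqref{four} gives $y_1+y_n \geq 0$ and $kK_{1n} + y_1 + y_n + \frac{y}{k-1} \geq 0$. Since $k \geq 4$, it also gives $y \geq 0$. By \eqref{ricS}, $y_n-y_1 \geq \frac{1}{2}(X_n-X_1)$. We may assume $s>0$, and then $y_n - y_1 \geq \frac{1}{4}\tr X$. In particular, $y_n \geq 0$, and
\[Z \geq (y_n-y_1) + (k-4) y_n \geq \tfrac{1}{4} \tr X.\]

Thus, the vector field points strictly into $\mathcal{E}$ wherever $X \neq 0$. The subspace $\{X=0\}$ is preserved by the flow, and its complement is dense in $\mathcal{E}$. Hence, $\mathcal{E}$ is preserved. It follows that $\cD$ is invariant and satisfies (ii). \\

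\textit{Step 6:} We turn to (iii). We add the conditions $\tr X \geq \delta\rho$ and $\rho \geq \delta \tr X - A$. By \eqref{trace}, equality in the first implies $(\tr X - \delta\rho)' \geq 2\rho \tr X + |X|^2$. Moreover, $(\rho - \delta \tr X)' \geq (\beta - C\delta)|X|^2$. Hence, both conditions are preserved if $\delta$ is small. They define an invariant set $F_0 \subset \cD$. By Step 1, $F_0$ contains the cylinders and a conical neighborhood of $I$. It contains the given compact set if $\delta$ is small and $A$ is large. To see this, lift $R-\delta_1 I$ to $\mathcal{E}$ for a small fixed $\delta_1>0$, and add $\delta_1 (I,0,0) \in \mathcal{E}$.

On $F_0$, we have $\scal \leq C\tr X$ and $\Ric_{11}+\Ric_{22} \geq 2\rho$. In view of \eqref{margin}, Theorem \ref{bt} gives $F_0 + A_1 I \subset \hat{C}(b_0)$ for all large $A_1$. In particular, $\hat{C}(b_0)$ contains the cylinders. For a cylinder, $Q(R)$ is a multiple of $R$, so $R$ cannot lie on the boundary of a transversally invariant cone. Hence, the invariant cone $\bigcap_{b \geq b_0} \hat{C}(b)$ contains the cylinders. By \eqref{algebra}, its span contains a non-zero Weyl tensor, and so is the whole space. Averaging over $O(n)$ shows that $I$ is an interior point.

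The iteration in Theorem 4.1 of \cite{Bohm-Wilking} (see also \cite{Brendle3}, Lemma 2.6) now gives a sequence $b_j \nearrow \bar{b}$ such that
\[F_1 = \{R \in F_0: R + 2^j A_1 I \in \hat{C}(b_j) \text{ for all } j\}\]
is invariant. For large $A_1$, the set $F_1$ still contains the compact set, the cylinders, and a conical neighborhood of $I$. By Theorem \ref{bt}, $R + f(\scal) I \in PIC1$ on $F_1$, where $f$ is positive, concave, and nondecreasing, and $f(x)/x \to 0$ as $x \to \infty$. \\

\textit{Step 7:} It remains to make the degenerate tensors round. Suppose first that $R \in PIC1$. For orthonormal vectors $v,e_1,e_2,e_3$ and $z=e_1+ie_2$, the Hermitian form $R(z,\cdot,\bar{z},\cdot)$ is nonnegative on the span of $v$ and $e_3$. Hence, $R(v,\cdot,v,\cdot)$ is two-nonnegative on $v^\perp$, and so is bounded by $C\Ric(v,v)$. The Cauchy-Schwarz inequality then bounds $R_{1v13}+R_{2v23}$ and $R_{12v3}$ by $C(\scal \Ric(v,v))^{1/2}$. These expressions control the remaining components of $R(v,\cdot,\cdot,\cdot)$.

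For $R \in F_1$, let $q = \Ric(v,v) + 4(n-1) f(\scal) > 0$, and let $R_v$ be the restriction of $R$ to $v^\perp$. If $q \leq \scal$, the preceding estimates give
\begin{equation}
\label{split}
|R(v,\cdot,v,\cdot)| \leq Cq, \qquad |R(v,\cdot,\cdot,\cdot)|^2 \leq Cq \scal.
\end{equation}
Recall that $\iota \geq c \scal$ on $F_1$. Hence, if $q/\scal$ is small, $R_v$ lies in the cone $\mathcal{N}$ over a fixed compact subset of the interior of $PIC1$ in dimension $n-1$. Apply Theorem \ref{pic1} to a neighborhood of this subset. We may assume that the resulting set $P$ contains $0$, since $\lambda P$ is invariant for each $\lambda>0$. The gauge $\psi(T) = \inf\{\lambda>0: T \in \lambda P\}$ is convex, is nonincreasing along the ODE, and vanishes exactly on the ray through $I$. After an infimal convolution with a large multiple of the norm, $\psi$ is globally Lipschitz and is unchanged near $\mathcal{N} \setminus \{0\}$. Define the convex set
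\[F = \{R \in F_1: \psi(R_v) \leq A_2 \scal^{1-\alpha} q^\alpha \text{ for all unit vectors } v\}.\]
If $A_2$ is large, then $q/\scal$ is small whenever equality holds and $R \neq 0$. By \eqref{split}, we then have $q' \geq -Cq\scal$ and
\[\psi(R_v)' \leq C \, |Q(R)_v - Q(R_v)| \leq Cq \scal.\]
We fix $\alpha$ so small that the logarithmic derivative of $\scal^{1-\alpha} q^\alpha$ is at least $\frac{1}{n}\scal$. The derivative of the right hand side is then at least $\frac{1}{n} A_2 \, q \scal$. Hence, $F$ is invariant for large $A_2$. On cylinders, near $I$, and on the given compact set, we have $\psi(R_v) \leq C\min\{q,\scal\}$, so these lie in $F$. Finally, an element of the asymptotic cone with $\Ric(v,v)=0$ satisfies $R(v,\cdot,\cdot,\cdot)=0$ and $\psi(R_v)=0$. This proves (iii). \\

\section{Surgery and a local curvature estimate}
\label{local}

From now on, we fix an admissible cone $\cD$ in dimension $n \geq 5$. All orbifolds have isolated singularities.

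An \emph{$\varepsilon_0$-neck of radius $h$} is a region $S^{n-1}/\Gamma \times [-\varepsilon_0^{-1},\varepsilon_0^{-1}]$ on which $h^{-2} g$ is $\varepsilon_0$-close in $C^{[1/\varepsilon_0]}$ to the standard metric $\bar{g}$. Here, $\Gamma \subset O(n)$ acts freely on $S^{n-1}$. We use Hamilton's surgery \cite{Hamilton3}. Fix a smooth function $\varphi$ with $\varphi=0$ for $z \leq 0$, $\varphi = e^{-1/z}$ for small $z>0$, and $0<\varphi'' \leq 1-\varphi'^2$ for $z>0$, with equality for large $z$. On each half of the neck, let $z$ be the height function, increasing toward the center and equal to $5$ there. We replace the part $\{0 \leq z \leq 5\}$ by $S^{n-1}/\Gamma \times [0,\infty)$ with the metric $e^{-2\varphi}(\chi g + (1-\chi) h^2 \bar{g})$, closed up by one point. Here, $\chi=1$ for $z \leq 1$ and $\chi=0$ for $z \geq 2$.

We call the new region $\{z \geq -10\}$ a \emph{cap}, and we say that the surgery \emph{affects} the caps and the region which they replace. On a cap, $\scal$ is comparable to $h^{-2}$ and $|DR| \leq Ch^{-3}$. A minimizing geodesic between points outside the caps cannot reach $\{z \geq 0\}$, so distances between such points do not decrease. In a \emph{Ricci flow with surgery}, we allow these operations, with a fixed $h$ and a small fixed $\varepsilon_0$, and we allow components to be discarded.

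\begin{proposition}
\label{surgery}
Let $F$ be as in Definition \ref{admissible}. If $\varepsilon_0$ is small, depending only on $F$, then surgery preserves the condition $R \in F$.
\end{proposition}

\textbf{Proof.}
For small $z>0$, we have $\varphi + \varphi' = o(\varphi'')$. Hence, the new curvature tensor is
\[\tilde{R} = (1-\varphi'') R + \varphi'' \, \big( R + h^{-2} (dz^2 \owedge \id + o(1)) \big).\]
The tensor in parentheses is close to $\frac{1}{2} h^{-2} I$, so $\tilde{R} \in F$ by convexity. If $z$ is bounded away from $0$, then $h^2 \tilde{R}$ is close to the curvature tensor of $e^{-2\varphi} \bar{g}$, which is
\[e^{2\varphi} \big( (1-\varphi'^2-\varphi'') (\tfrac{1}{2} \id - dz^2) \owedge \id + \tfrac{1}{2} \varphi'' I \big).\]
This stays in a compact subset of the interior of a cone contained in $F$. \\

Let $E = \frac{1}{2} \scal \id - \Ric$. For $R \in \cD$ and a unit vector $v$, we have $E(v,v) = \frac{1}{2} \scal(R_v) \geq c \, \iota \geq c \, |\Ric_0|$. We also have $E(v,v) \geq \frac{n-2}{2n} \scal - |\Ric_0|$. Hence, there exists $\delta_0>0$ such that the condition
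\begin{equation}
\label{near}
\scal>0, \qquad \dist(R,\cD) \leq \delta_0 \scal
\end{equation}
implies $|R| \leq C\scal$ and $E \geq c \scal \id$.

We combine this with the second Bianchi identity, in the spirit of Hamilton's gradient estimate \cite{Hamilton1}. Let $Z = DR - d\log\scal \otimes R$. Since $\operatorname{div} E = 0$, we have $|E(\nabla \log\scal)| \leq C|Z|$. Hence, $|\nabla \scal| \leq C|Z|$ and $|DR| \leq C|Z|$. For small $\kappa>0$, the function $\phi = \scal - \kappa |R|^2/\scal$ lies between $\frac{1}{2}\scal$ and $\scal$, and
\[(\partial_t-\Delta)\phi \geq 2\kappa \, \frac{|Z|^2}{\scal} - C\scal^2 \geq \alpha \, \frac{|\nabla\phi|^2}{\phi} - C\scal^2\]
for some $\alpha \in (0,1)$. Therefore, the superlinear quantity $\Phi = \phi^{1+\alpha}$ satisfies
\begin{equation}
\label{Phi}
(\partial_t-\Delta)\Phi \geq -C\scal \Phi.
\end{equation}

\begin{theorem}
\label{harnack}
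There are positive constants $c_1,c_2,C$, depending only on $\cD$, with the following property. Let $(x,t_0)$ be a point in a Ricci flow with surgery which satisfies \eqref{near}, and let $\ell = \min\{\scal(x,t_0)^{-1/2},t_0^{1/2}\}$. Suppose that $|t-t_0| \leq c_2\ell^2$, and that no surgery between these two time slices affects a point within distance $c_1\ell$ of $x$. Then $\scal \leq C\ell^{-2}$ on $B_{g(t)}(x,c_1\ell)$.
\end{theorem}

\textbf{Proof.}
Let $0<\tau \leq t_0$. For $|t-t_0| \leq \tau$, put $\hat{t} = t-t_0+2\tau$ and
\[s = \tau\scal, \qquad u = \min\{s,1\}, \qquad w = \tau \, (\scal - A \, \hat{t}^\alpha \Phi)_+.\]

\textit{Step 1:} Where $w>0$, we have $A(\hat{t}\scal)^\alpha \leq 4$, and \eqref{Phi} gives
\[(\partial_t-\Delta) w \leq \tau \scal^2 \big( C - \tfrac{\alpha A}{4} (\hat{t}\scal)^{\alpha-1} \big).\]
Hence, for a large constant $A$, the function $w$ is a subsolution of the heat equation which vanishes where $s \geq 1$. The function $u$ is a supersolution, and $w \leq u$. Moreover, there is a constant $b \in (0,1)$ such that $w \geq s/2$ wherever $s \leq b$. \\

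\textit{Step 2:} We construct a function $v$ which solves the heat equation between surgeries and satisfies
\begin{equation}
\label{bernstein}
w \leq v \leq u, \qquad 2(\hat{t}-\tau) |\nabla v|^2 + v^2 \leq A_0^2
\end{equation}
for a large constant $A_0$. We start with $v=u$ at time $t_0-\tau$. Under the Ricci flow, $|\nabla v|^2$ is a subsolution. So the maximum principle preserves \eqref{bernstein} between surgeries.

The second inequality says that $\arcsin(v/A_0)$ has Lipschitz constant at most $(2(\hat{t}-\tau))^{-1/2}$. At a surgery, we extend this function over the caps with the same Lipschitz constant. This is possible since distances outside the caps have not decreased. We then truncate the extension so that $w \leq v \leq u$. On a cap, $w$ and $u$ are constant unless $\tau \leq Ch^2$. In the latter case, their gradients are at most $C\tau h^{-3} \leq C\tau^{-1/2}$. Hence, \eqref{bernstein} survives the truncation if $A_0$ is large. \\

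\textit{Step 3:} Let $\tau = \frac{b}{16} \ell^2$, so that $s(x,t_0) \leq \frac{b}{16}$. For $|t-t_0| \leq \tau/2$, we have $|\nabla v| \leq C\tau^{-1/2}$. Suppose that $s(x,t) \leq b/4$. Then $v<b/2$ on $B_{g(t)}(x,c_1\ell)$ for a suitable $c_1$. Since $w \leq v$, the function $s$ omits the value $b$ on this ball. By connectedness, $s<b$ there.

Thus, as long as $s(x,\cdot) \leq b/4$, the function $v$ solves the heat equation on a ball of bounded curvature and has bounded gradient. Comparison with barriers which are quadratic in the distance from $x$ gives $|v(x,t)-v(x,t_0)| \leq C(|t-t_0|/\tau)^{1/2}$. If $c_2$ is small, it follows that $s(x,t) \leq 2v(x,t)<b/4$. The assertion follows by continuity. \\

The same quantity controls the distance from $\cD$ where $t\scal$ is small.

\begin{proposition}
\label{violation}
There exists $a \in (0,1)$, depending only on $\cD$, such that the following holds. Consider a Ricci flow with surgery such that $\scal>0$ and $\dist(R,\cD) \leq \frac{\delta}{2}\scal$ at time $0$, where $0<\delta<\delta_0$. Suppose that $R \in \cD$ on $\{t\scal \geq a\}$, and that surgeries affect only this set. Then $\dist(R,\cD) \leq \delta\scal$ everywhere.
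\end{proposition}

\textbf{Proof.}
By continuity, we may assume \eqref{near}. Since $\cD$ is invariant, $d = \dist(R,\cD)$ satisfies $(\partial_t-\Delta) d \leq C_0 \scal d$ in the viscosity sense (cf. \cite{Hamilton2}). On $\{t\scal \leq a\}$, the function $y = \scal + t^\alpha\Phi$ is at most $2\scal$. By \eqref{Phi},
\[(\partial_t-\Delta) y \geq \scal^2 \big( \tfrac{\alpha}{4} (t\scal)^{\alpha-1} - C \big) > C_0 \scal y\]
there, if $a$ is small. The maximum principle gives $d \leq \frac{\delta}{2} y$ on this set. \\

\section{Almost symmetric components}
\label{symmetric}

We have no lower bound for the injectivity radius. Therefore, all limits will be \emph{local limits}. Given parabolic neighborhoods with bounded curvature, we pull back the flows to a small ball in $\mathbb{R}^n$ by the exponential map, and pass to a smooth limit using Shi's estimates.

\begin{definition}
A compact connected orbifold is \emph{$\eta$-symmetric} if, after scaling, its curvature tensor is everywhere $\eta$-close to that of a fixed symmetric space with $\Ric=g$, and $|D^m R| \leq \eta$ for $1 \leq m \leq \eta^{-1}$.
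\end{definition}

\begin{proposition}
\label{dichotomy}
Given $\eta>0$, there exists $\delta \in (0,\delta_0)$ with the following property. Consider a Ricci flow with surgery such that $\scal>0$ and $\dist(R,\cD) \leq \delta\scal$ up to a time $t \geq \delta^{-1}h^2$. Suppose that at a point $(x,t)$ we have $t\scal = a$, and $R - \delta\scal I$ is not in the interior of $\cD$. Then the component of $x$ at time $t$ is $\eta$-symmetric.
\end{proposition}

\textbf{Proof.}
Consider a sequence of counterexamples with $\delta_j \to 0$, scaled so that $t=1$. \\

\textit{Step 1:} By Theorem \ref{harnack}, the curvature is bounded on a backward parabolic neighborhood of $(x_j,1)$ of a fixed size. No surgery can affect it, since $h_j \to 0$. In a local limit, we have $R \in \cD$, and $R \in \partial\cD$ at the base point. The nonnegative function $\mu = \max\{m: R-mI \in \cD\}$ satisfies $(\partial_t-\Delta)\mu \geq -C\mu$ in the viscosity sense. By the strict maximum principle, $R \in \partial\cD$ everywhere.

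At any point, let $\xi$ be a non-zero linear functional with $\xi \geq 0$ on $\cD$ and $\xi(R)=0$, extended by parallel transport. Then $\xi(Q(R)) = (\partial_t-\Delta) \, \xi(R) \leq 0$. Property (ii) of Definition \ref{admissible} implies $\Ric_0=0$. By Schur's lemma, $\Ric = \lambda g$ at time $1$, where $\lambda = a/n$.

We can repeat this argument at any point within a fixed distance of $x_j$, with the same constants. Hence, $\Ric - \lambda g \to 0$ on balls of any fixed radius. By Myers' theorem, the components have bounded diameter. We cover them by a bounded number of small balls, and pass to a local limit on each. \\

\textit{Step 2:} We claim that these limits are locally symmetric. For compact Einstein manifolds with $R \in PIC$, this is a theorem of Brendle \cite{Brendle2}, and we adapt his argument. The limits are real analytic and are related by local isometries, so they have the same holonomy representation. Suppose that some de Rham factor is not locally symmetric. By Berger's theorem, it has dimension $k \geq 4$ and holonomy $SO(k)$, $U(k/2)$, or $Sp(k/4)Sp(1)$. Its curvature tensor can be written as $R_0+W$. Here, $R_0$ is the parallel curvature tensor of $S^k$, $\mathbb{CP}^{k/2}$, or $\mathbb{HP}^{k/4}$ with Einstein constant $\lambda$. We have $Q(R_0)=2\lambda R_0$ and $B(R_0,W)=0$.

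Let $\mathcal{O}$ be the orbit of a highest root vector in $\mathfrak{so}(k,\mathbb{C})$, $\mathfrak{sl}(k/2,\mathbb{C})$, or $\mathfrak{sp}(k/4,\mathbb{C})$, respectively. For $\mathfrak{so}(4,\mathbb{C})$, we treat the two simple ideals, and the two halves of $W$, in turn. The elements of $\mathcal{O}$ represent isotropic planes, and the holonomy group is transitive on the projectivization of $\mathcal{O}$. There, $R_0(\zeta,\bar\zeta)/|\zeta|^2$ is a positive constant, while $W(\zeta,\bar\zeta)/|\zeta|^2$ has mean zero and determines $W$.

Let $\kappa \in [0,1]$ be the minimum of $R(\zeta,\bar\zeta)/R_0(\zeta,\bar\zeta)$ over all points, all factors of this type, and all $\zeta \in \mathcal{O}$. It is attained in the interior of one of the balls. The set of isotropic planes of zero curvature is invariant under parallel transport \cite{Brendle-Schoen2}. Since $W$ has mean zero, this implies $\kappa>0$. Let $S = R-\kappa R_0$. The equation $\Delta R + Q(R) = 2\lambda R$ gives
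\[\Delta S + Q(S) = 2\lambda S - 2\lambda\kappa(1-\kappa) R_0.\]
At a minimizing $\zeta$, the left hand side is nonnegative by Lemma \ref{wilking}, and $S(\zeta,\bar\zeta)=0$. Hence, $\kappa=1$ and $W=0$, contrary to our assumption.

Thus, all the limits are locally isometric to one symmetric space. Consequently, the components are $\eta$-symmetric for large $j$. \\

\begin{proposition}[cf. M.~Min-Oo, E.~Ruh \cite{MinOo-Ruh}]
\label{biquotient}
If $\eta$ is small, depending only on $n$, then an $\eta$-symmetric orbifold is diffeomorphic to a piece of type (b) or (c) in Theorem \ref{classification}.
\end{proposition}

\textbf{Proof.}
There are finitely many models, so we may fix one. Let $K \subset O(n)$ be the stabilizer of its curvature tensor $R_0$, let $\mathfrak{g} = \mathfrak{k} \oplus \mathbb{R}^n$ be its isometry algebra, and let $G$ be the corresponding compact simply connected group. Consider the frames in which $R_0$ is the point of $O(n) \cdot R_0$ closest to $R$. They form a compact manifold $P$, and our orbifold is $P/K$. The $\mathfrak{k}$-part of the connection form and the solder form define a $K$-equivariant coframe $\varpi: TP \to \mathfrak{g}$. We equip $P$ with the metric $|\varpi|^2$. As $\eta \to 0$, the curvature $\Omega = d\varpi + \frac{1}{2}[\varpi,\varpi]$ tends to $0$ smoothly, and $P$ converges locally to $G$.

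Let $d$ now denote the differential twisted by $\varpi$, and let $\Box = dd^*+d^*d$. On $\mathfrak{g}$-valued two-forms, $\Box$ has a uniformly bounded inverse in H\"older norms. Otherwise, Schauder estimates would give a non-zero harmonic form on a ball in $G$. By taking further local limits, we could continue it along every path, and hence to all of $G$. This is impossible, since the flat bundle is trivial and $H^2(G;\mathbb{R})=0$.

Solve $\Box\beta = \Omega$, and replace $\varpi$ by $\varpi - d^*\beta$, keeping the metric fixed. The new curvature is $d^*d\beta + \frac{1}{2}[d^*\beta,d^*\beta]$. Since $d\Omega=0$, we have
\[\Box(d^*d\beta) = d(d^*)^2 d\beta - d^* d^2 d^*\beta, \qquad d^2 = [\Omega,\cdot].\]
So the $C^{1,1/2}$-norm of the new curvature is at most $C\|\Omega\|_{C^{1,1/2}}^2$. Iterating, we obtain a flat $K$-equivariant coframe $\varpi'$ of class $C^2$ near $\varpi$. It identifies the universal cover of each component of $P$ with $G$, and $K$ acts by isometries of $|\varpi'|^2$. Thus, $P/K$ is diffeomorphic to $G/K'$, where $K'$ is the group of lifts.

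For $\xi \in \mathfrak{k}$ with action field $\xi^P$, let $\psi(\xi) = \xi - \varpi'(\xi^P)$. Flatness and equivariance imply that, at each point, $\psi: \mathfrak{k} \to \mathfrak{g}$ is a homomorphism. It is also small. If the model has no Hermitian factor, then $\mathfrak{k}$ is semisimple, and so $\psi=0$. In this case, $\varpi'$ is a flat Cartan connection, and $P/K$ carries a locally symmetric metric. \\

\section{The regions of high curvature}
\label{necks}

We fix a set $F$ as in Definition \ref{admissible}, and $\varepsilon_0$ as in Proposition \ref{surgery}. Let $r = ((n-1)(n-2)/\scal)^{1/2}$, and let $\lambda_1$ be the smallest eigenvalue of $\Ric$. We consider Ricci flows with surgery, at times $t \geq t_1$, which satisfy \eqref{near} and
\begin{equation}
\label{apriori}
R \in F \text{ wherever } \scal \geq Q_0, \qquad r \geq h/\Lambda.
\end{equation}
The positive numbers $t_1$ and $Q_0$ are fixed. The constants in Lemma \ref{caps} and Proposition \ref{neck} do not depend on $\Lambda$, but $h$ is assumed to be small depending on $\Lambda$. Note that $\Ric \geq -o(h^{-2})$ as $h \to 0$, for each fixed $\Lambda$.

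\begin{lemma}
\label{splitting}
Consider a Ricci flow on a ball, with positive scalar curvature and with curvature in the asymptotic cone of $F$. If $\lambda_1=0$ at a point of the final slice, then this slice is locally isometric to a round cylinder. If $\lambda_1>0$ at such a point, then $R$ lies in the interior of $PIC1$ there.
\end{lemma}

\textbf{Proof.}
In the first case, Hamilton's strict maximum principle \cite{Hamilton2} shows that the flow locally splits off a line. The other factor has constant curvature by property (iii) and Schur's lemma.

In the second case, suppose that $R \in \partial PIC1$. Then the same holds at slightly earlier times. Since $\iota>0$ and $\Ric>0$, the metric is locally irreducible, and is not K\"ahler or quaternionic-K\"ahler. If it is locally symmetric, it is round by \cite{Micallef-Moore}. So the holonomy group is $SO(n)$. By \cite{Brendle-Schoen2}, equality in the $PIC1$ condition is preserved under parallel transport. Hence, it holds for all frames, and $\scal=0$. This is a contradiction. \\

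\begin{lemma}
\label{caps}
There exists $c_0>0$ such that each point $(y,t)$ with $r \leq 2h$ has one of the following properties:
\begin{itemize}
\item[(A)] The backward parabolic neighborhood of radius $c_0 r$ is unaffected by surgery, and $\scal \leq Cr^{-2}$ there.
\item[(B)] We have $r \geq c_0 h$, and no minimizing geodesic with endpoints outside $B(y,h/c_0)$ passes within distance $5h$ of $y$.
\end{itemize}
\end{lemma}

\textbf{Proof.}
Let $V$ be the union of a new cap with the adjacent piece of the neck of length $100h$. As long as lengths in $V$ change by at most a factor $2$, the set $V$ is a \emph{dead end}: a minimizing geodesic with endpoints outside $V$ stays at distance at least $10h$ from the cap. Indeed, $\partial V$ has diameter less than $7h$.

By Theorem \ref{harnack}, we have $\scal \leq Ch^{-2}$ on $V$, and $V$ remains a dead end, for a time $ch^2$, unless another surgery affects a point within distance $h$ of $V$. The neck of the first such surgery would contain $V$. A long minimizing geodesic in that neck would then pass within distance $4h$ of the cap. Hence, there is no such surgery.

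If (A) fails for small $c_0$, then Theorem \ref{harnack} shows that $y$ was within distance $h$ of a new cap less than $ch^2$ units of time earlier. This gives (B). \\

\begin{proposition}
\label{neck}
(i) Given $\varepsilon_1>0$, there exists $L(\varepsilon_1)$ such that the following holds. If a point with $r \leq h$ is the midpoint of a minimizing geodesic of length $2L(\varepsilon_1) r$, then it has property (A), and it is the center of an $\varepsilon_1$-neck of radius $r$.

(ii) Given $L'$, there exists $\mu>0$ such that the following holds. If $r \leq \mu h$ and $\lambda_1 \leq \mu\scal$ at $y$, then $r \leq 2r(y)$ on $B(y,L' r(y))$.
\end{proposition}

\textbf{Proof.}
For (i), take a sequence of counterexamples with $L_j \to \infty$, scaled so that $r=1$ at the midpoint. We may take $h_j$ so small that $\Ric \geq -L_j^{-2}$ after scaling. The second variation formula gives
\[\int_{-L_j}^{L_j} \Big( 1-\frac{|s|}{L_j} \Big)^2 \Ric(\gamma_j',\gamma_j') \, ds \leq \frac{2(n-1)}{L_j}.\]
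By Lemma \ref{caps}, the midpoint has property (A). Hence, we obtain a local limit in which $\Ric(\gamma',\gamma')=0$. By Lemma \ref{splitting}, it is a piece of a cylinder, and $\gamma$ is parallel to the axis. At nearby points, we have $r \to 1$ and $\lambda_1 \to 0$, so we can repeat the argument. All points reached in this way are within distance $4$ of $\gamma_j$, so (B) never occurs. Thus, the metrics are locally close to the cylinder on balls of any fixed radius.

By Section C of \cite{Hamilton3}, such a region is the image of a long cylinder under an almost isometric local diffeomorphism in normal form. This normal form is unique up to standard isometries. Hence, the identifications made by this map are standard isometries. Since $\gamma_j$ is minimizing, they preserve the height function on the middle part. They therefore form a finite subgroup of $O(n)$, which acts freely because singularities are isolated. This proves (i).

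In (ii), property (A) holds wherever $r<c_0h$. The same propagation argument shows that $r/r(y) \to 1$ on $B(y,L'r(y))$ as $\mu \to 0$. \\

\begin{proposition}
\label{discard}
Given $D$ and $\Lambda$, the following holds for small $h$. A compact connected orbifold with $R \in F$ and $h/\Lambda \leq r \leq Dh$ is an orbifold connected sum of quotients of $S^n$ and $S^{n-1} \times \mathbb{R}$ by standard isometries.
\end{proposition}

\textbf{Proof.}
We run the smooth Ricci flow for a time $c(h/\Lambda)^2$. Afterwards, we may take local limits at every point as $h \to 0$.

\textit{Case 1:} Suppose that the diameter is at most a fixed multiple of $h$, and consider a sequence with $h_j \to 0$. If $\min \lambda_1/\scal \to 0$, then the orbifolds are everywhere locally close to a cylinder by Lemma \ref{splitting}. Hamilton's normal form then exhibits them as quotients of $S^{n-1} \times \mathbb{R}$ by standard isometries. Otherwise, Lemma \ref{splitting} shows that $R$ lies in the interior of $PIC1$, along a subsequence. These orbifolds are spherical by \cite{Brendle1}; see Section 5 of \cite{Bohm-Wilking} for the orbifold case.

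\textit{Case 2:} In general, we perform surgery on a maximal family of disjoint $\varepsilon_0$-necks, of any radii. The resulting components have $R \in F$. Suppose that one of them contains a minimizing geodesic which is very long compared to $h$. Its middle part avoids the caps, as these lie in dead ends. As in Proposition \ref{neck}, the uncut orbifold is locally close to a cylinder on a large ball around the midpoint. A cut in this region would create a dead end next to the geodesic. So there is no such cut, and we find an $\varepsilon_0$-neck disjoint from the chosen ones. This contradicts maximality. Hence, Case 1 applies to every component. \\

\section{Construction of the flow}
\label{construction}

We now prove Theorems \ref{flow} and \ref{classification}. By Theorem \ref{cones}, there is an admissible cone $\cD$, depending only on $n$ and $\theta$ (or $\sigma$), such that $\dist(R,\cD) \leq C\varepsilon\scal$ for $g_0$. Choose $\eta$ as in Proposition \ref{biquotient}, or smaller. Let $\delta$ be given by Proposition \ref{dichotomy}, and choose $\varepsilon$ so that $C\varepsilon \leq \delta/2$.

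The remaining constants may depend on $g_0$. Let $T = n/(2\min \scal_{g_0})$, and choose $t_1>0$ so that the smooth flow satisfies $t\scal<a$ on $[0,t_1]$. Let $F$ be a set as in Definition \ref{admissible} which contains
\[\{R: R-\delta\scal I \in \cD, \ a/T \leq \scal \leq a/t_1\}.\]
This determines $\varepsilon_0$ and $L = L(\varepsilon_0)$. By Theorem \ref{harnack}, there is a constant $D$ such that, for small $h$, points with $r>Dh$ have distance more than $Lh$ from points with $r \leq h$. We also arrange that $r<Dh$ on caps. We will choose $\Lambda$ in Step 4, and $h$ last.

We run the Ricci flow, and apply the following rules, in this order of priority, whenever one of them is applicable:
\begin{itemize}
\item[(R1)] Discard a component if it contains a point where $t\scal=a$ and $R-\delta\scal I$ is not in the interior of $\cD$.
\item[(R2)] Discard a component if $r \leq Dh$ everywhere on it.
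\item[(R3)] If a point with $r=h$ is the midpoint of a minimizing geodesic of length $2Lh$, perform surgery on the $\varepsilon_0$-neck centered there.
\end{itemize}
These are closed conditions. The use of minimizing geodesics to locate necks is similar to \cite{Haslhofer-Kleiner}. We continue as long as $r \geq h/\Lambda$. \\

\textit{Step 1:} We verify the pinching assumptions. The minimum of the scalar curvature is not lowered by the rules, so $t \leq T$. Between applications of the rules, we have $R \in F$ on $\{t\scal=a\}$, by (R1). The maximum principle and Proposition \ref{surgery} give $R \in F$ on $\{t\scal \geq a\}$. For small $h$, surgeries affect only this set. Hence, Proposition \ref{violation} gives $\dist(R,\cD) \leq \delta\scal$ everywhere. Inductively, \eqref{near} and \eqref{apriori} hold, and Proposition \ref{neck} provides the neck required in (R3). \\

\textit{Step 2:} We claim that there are finitely many surgeries. The center of each one has property (A), and a ball around it is removed. Consider the surgeries in a time interval of length $c_0^2h^2$. Tracing these balls back to the beginning of the interval, we obtain disjoint balls of radius $ch$ in a compact orbifold. This proves the claim. It follows that only finitely many components are discarded. \\

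\textit{Step 3:} We next find $\mu \in (0,c_0)$, independent of $\Lambda$, such that $\lambda_1>\mu\scal$ on $\{r \leq \mu h\}$ whenever no rule is applicable. Let $\varepsilon_1$ be small, let $L_1 = \max\{L(\varepsilon_1),2L,\varepsilon_1^{-1}\}$, and choose a small $\mu$ as in Proposition \ref{neck}(ii) with $L' = 2L_1$. Suppose that the claim fails at $y$.

Since (R2) does not apply, there is a minimizing unit speed geodesic $\gamma$ from $y$ to a point with $r>Dh$. Write $r(s) = r(\gamma(s))$, and let $s_*$ be the first parameter with $r(s_*)=h$. The geodesic extends for a length $Lh$ beyond $s_*$. Since (R3) does not apply, we have $s_*<Lh$.

Let $s_1 = 2L_1r(0)$. By the choice of $\mu$, we have $s_1<s_*$ and $r(s_1) \leq s_1/L_1$. Hence, $y_1 = \gamma(s_1)$ is the center of an $\varepsilon_1$-neck, with some group $\Gamma$. Let $s_2 \in (s_1,s_*)$ be the first parameter after $s_1$ with $r(s_2) = s_2/L$. For $s \in [s_1,s_2]$, the point $\gamma(s)$ is the center of an $\varepsilon_0$-neck. These necks overlap, so their groups all have order $|\Gamma|$. With $s_0 = r(s_1)/(2\varepsilon_1) \leq s_2$, we obtain
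\[\frac{\operatorname{vol} B(y_1,s_0)}{s_0^n} \leq \frac{C\varepsilon_1^{n-1}}{|\Gamma|}, \qquad \frac{\operatorname{vol} B(y_1,2s_2)}{s_2^n} \geq \frac{c}{L^n |\Gamma|}.\]
Recall that $s_2<Lh$ and $\Ric \geq -o(h^{-2})$. If $\varepsilon_1$ is small depending on $L$, this contradicts the Bishop-Gromov inequality. \\

\textit{Step 4:} We now choose $\Lambda$. Points with $r \leq \mu h$ have property (A). By Step 3 and Lemma \ref{splitting}, the tensor $h^2R$ lies in a fixed compact subset of the interior of $PIC1$ wherever $r=\mu h$, if $h$ is small. Let $P$ be the invariant set given by Theorem \ref{pic1} for this subset. It does not depend on $\Lambda$ or $h$. Surgeries do not affect $\{r \leq \mu h\}$, so the maximum principle gives $h^2R \in P$ on this set.

Consider a sequence of points at which $r/h \to 0$. Every local limit at the scale $r$ has constant curvature, by the choice of $P$ and Schur's lemma. Propagating this and using Myers' theorem, we see that $r/h \to 0$ on the whole component. So (R2) is applicable. Therefore, there is a constant $\Lambda$ such that $r>2h/\Lambda$ whenever no rule is applicable. With this choice, the restriction $r \geq h/\Lambda$ never stops the construction. \\

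\textit{Step 5:} By Steps 2 and 4, the flow continues until all components have been discarded. This happens by time $T$, which proves Theorem \ref{flow}. Reversing the surgeries exhibits $M$ as an orbifold connected sum of the discarded components. Those discarded under (R1) are described by Propositions \ref{dichotomy} and \ref{biquotient}. Those discarded under (R2) are described by Proposition \ref{discard}. This proves Theorem \ref{classification}.

Finally, suppose that $n \geq 6$ and $g_0$ has positive isotropic curvature. For small $\theta$, its curvature lies in the interior of $\cD$, and we may choose $F$ to contain it. Then $R \in F$ at all times, and rule (R1) can be omitted. In this case, all pieces are quotients of $S^n$ or $S^{n-1} \times \mathbb{R}$.

\end{document}
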